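# The spine decomposition is sharp, and the Kesten–Stigum theorem on general type spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spine method bounds an additive martingale of a branching process by its conditional mean given one line of descent. We prove that this bound can always be reversed, with a universal constant. This gives necessary and sufficient conditions for $L^p$ convergence, for every $p\ge1$, with no assumption on the types, the offspring laws or the environment.

We then prove the almost sure Kesten–Stigum theorem on a general type space, assuming only that the normalised means converge, together with the exact $L\log L$ condition. This settles two questions of André and Duchamps and removes the auxiliary hypotheses from the Engländer–Harris–Kyprianou strong law. Finally, we identify exactly which part of an arbitrary measure survives a Mandelbrot cascade or a log-correlated Gaussian multiplicative chaos.

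## 1. Results

Hardy and Harris [HH] prove $L^p$ convergence, $1<p\le2$, for three branching diffusions by applying Jensen's inequality to the spine decomposition. In each model a separate argument shows that the resulting condition is essentially necessary. They expect the method to extend to more general processes and to lead to theorems of Kesten–Stigum type. We show that the spine decomposition is exact for every branching process, and we prove the general Kesten–Stigum theorem.

### 1.1 The spine inequality

We use the framework of Biggins and Kyprianou [BK]. Individuals $u\in\bigcup_{n\ge0}\mathbb N^n$ have types in an arbitrary measurable space. Each independently produces a *family*, the sequence of its children's types, with a law depending measurably on its own type. The *weight* $w_u\in[0,\infty)$ is a measurable function of the type of $u$, and $w_\varnothing>0$.

The only assumption is that, for each type, the expected total weight of the children equals the weight of the parent. Individuals of weight zero play no role, so finite families are included. A type may record the generation or the whole ancestral history.

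Let $\mathcal F_n$ be generated by the types in generations $0,\dots,n$. The additive martingale is
$$W_n=\sum_{|u|=n}w_u .$$
Let $\mathbb Q$ be the usual law of the tree with a distinguished ray $(\xi_n)$, the *spine*:
$$\mathbb Q(F\cap\{\xi_n=u\})=\mathbb E[w_u;F]/w_\varnothing,\qquad F\in\mathcal F_n,\ |u|=n .$$
We also write $\mathbb Q$ for expectation, so that $\mathbb E[W_n\varphi(W_n)]=w_\varnothing\mathbb Q[\varphi(W_n)]$ for finite $n$. Let $\Delta_k$ be the total weight of the siblings of $\xi_k$. The *spine decomposition* is
$$D_n=w_{\xi_n}+\sum_{k=1}^n\Delta_k .$$
It involves only the spine and its immediate siblings, so it is a functional of a single Markov chain. Both $W_n$ and $D_n$ converge $\mathbb Q$-a.s. in $(0,\infty]$ (Lemma 1).

**Theorem A.** *Let $0\le n\le\infty$.*

1. *For every concave nondecreasing $\varphi:(0,\infty)\to[0,\infty)$,*
$$\mathbb Q[\varphi(W_n)]\le \mathbb Q[\varphi(D_n)]\le 12\,\mathbb Q[\varphi(W_n)].$$
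2. *For every $q\ge1$,*
$$\mathbb Q[D_n^q]\le\mathbb Q[W_n^q]\le 2^{q^2}\,\mathbb Q[D_n^q].$$
3. *The events $\{W_\infty<\infty\}$ and $\{D_\infty<\infty\}$ coincide $\mathbb Q$-a.s., and*
$$\mathbb E W_\infty=w_\varnothing\,\mathbb Q(D_\infty<\infty).$$

*In particular, $W_n$ converges in $L^1(\mathbb P)$ if and only if $D_\infty<\infty$ $\mathbb Q$-a.s. For $p>1$, it converges in $L^p(\mathbb P)$ if and only if $\mathbb Q[D_\infty^{p-1}]<\infty$.*

The same holds in the continuous-time setting of [HH] (Section 2.4).

**Previous results.** The left-hand inequalities are Jensen's, and the sufficiency of $D_\infty<\infty$ is the classical spine argument [LPP, BK]. The reverse inequalities and the necessity are new.

The known general criteria [At, BK, O] leave a gap. Roughly, summability of the weights along the spine is sufficient for $L^1$ convergence, while only their boundedness is shown to be necessary. The gap has been closed for particular classes, most recently by André and Duchamps [AD] for countably many positive recurrent types, and by Iyer [I] for a single type in a varying environment.

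### 1.2 The Kesten–Stigum theorem

Let $Z_n=\sum_{|u|=n}\delta_{X_u}$ be a branching process with types in a countably generated measurable space $E$. Families may be finite or countably infinite. Suppose that $h:E\to(0,\infty)$ is measurable and
$$\mathbb E_xZ_1(h)=\rho h(x)\quad\text{for all }x,\qquad \rho>1 .$$
Let $W$ be the limit of the martingale $W_n=\rho^{-n}Z_n(h)$. The type of the spine is a Markov chain with kernel
$$Pg(x)=\frac{\mathbb E_xZ_1(hg)}{\rho h(x)}.$$

Our only further hypothesis is convergence of the means.

**(M)** There is a measure $\nu$ with $\nu(h)=1$ such that $\rho^{-n}\mathbb E_xZ_n(f)\to h(x)\nu(f)$ for every $x$ and every measurable $f$ with $|f|\le h$.

With $\pi(dx)=h(x)\nu(dx)$, this says that $P^ng\to\pi(g)$ pointwise for bounded $g$. No rate or uniformity is required.

Call $C\subset E$ *good* if $\pi(C)>0$, $\sup_Ch<\infty$, and for some $m\ge1$ and $\delta>0$,
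$$P^m(x,\cdot)\ge\delta\,\pi(\cdot\cap C)\qquad(x\in C).\tag{1}$$
By (M), $P$ is $\pi$-irreducible. The $C$-set theorem [MT, Theorem 5.2.1] then says that every set of positive $\pi$-measure has a subset of positive measure satisfying (1). So good sets exist.

Let $L_C$ be the sum of $\rho^{-|u|}h(X_u)$ over the *first returns to $C$*. These are the $u\ne\varnothing$ with $X_u\in C$ and with no type in $C$ strictly between $\varnothing$ and $u$.

**Theorem B.** *Assume (M).*

1. *If $f/h$ is bounded and measurable, then for every $x$,*
$$\rho^{-n}Z_n(f)\longrightarrow W\nu(f)\qquad\mathbb P_x\text{-a.s.}$$
*For each $f\in L^1(\nu)$ the same holds for $\nu$-almost every $x$.*
2. *Let $C$ be any good set. If*
$$\int_C\mathbb E_x[L_C\log_+L_C]\,\nu(dx)<\infty,$$
*then $\mathbb E_xW=h(x)$ for all $x$. Otherwise $W=0$ $\mathbb P_x$-a.s. for all $x$.*

Hypothesis (M) cannot be weakened in the nondegenerate case. If $\mathbb E_xW=h(x)$ for all $x$, then the conclusion of part 1 implies (M) by uniform integrability. The theorem does not address finer normalisations when $W=0$.

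**Theorem C.** *Let $(Z_t)_{t\ge0}$ be a time-homogeneous branching Markov process on a separable metric space, whose particles have positive lifetimes and right-continuous paths. Suppose that $\mathbb E_xZ_t(h)=e^{\lambda t}h(x)$, with $\lambda>0$ and $h$ positive and continuous. Suppose also that (M) holds as $t\to\infty$, with $\rho=e^\lambda$. Then for every $x$, $\mathbb P_x$-a.s.,*
$$e^{-\lambda t}Z_t(f)\longrightarrow W\nu(f)$$
*simultaneously for all continuous $f$ with $f/h$ bounded.*

**Previous results.** The finite-type theorem is due to Kesten and Stigum [KS].

- On general spaces, Asmussen and Hering [AH] require uniform convergence in (M). Bansaye, Berah and Cloez [BBC] require convergence in a weighted total variation norm at a rate $a_n$ with $\sum a_n/n<\infty$, together with a weighted uniform $L\log L$ bound.
- For countable $E$ and an irreducible, aperiodic, positive recurrent mean matrix, André and Duchamps [AD] prove a sharp $L\log L$ criterion and convergence in probability. They obtain almost sure convergence under an additional variance or entropy condition. They leave open both the removal of that condition and the extension to general type spaces.
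- For dyadic branching diffusions, Engländer, Harris and Kyprianou [EHK] prove the strong law for product-critical operators with principal eigenvalue $\lambda_c>0$. They also assume two $p$-th moment conditions, a bound on the spread of the support, and a matching mixing rate.

Theorem B settles both questions of [AD]. Convergence in their weighted $\ell^1$ norm follows from part 1 and Scheffé's lemma.

Theorem C removes all the additional assumptions of [EHK] from the strong law. Indeed, product-criticality means that the spine is a positive recurrent elliptic diffusion [EHK]. Its transition densities are positive, so its law converges in total variation by Doob's theorem, and (M) holds. The exact condition for $W$ to be nondegenerate in that setting is (6) below.

### 1.3 Multiplicative chaos over an arbitrary measure

Let $\mu$ be a finite measure. In both of the following models, the random measures $M_n$ converge weakly a.s. to a limit $M$, with $\mathbb EM\le\mu$. Kahane's nondegeneracy problem is to determine $\mathbb EM$.

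*Cascades.* Here $\mu$ lives on the boundary of a locally finite rooted tree. The vertices carry independent variables $Y_v\ge0$ of mean one, and
$$M_n(dx)=\prod_{k<n}Y_{x|k}\,\mu(dx).$$
Let $\hat Y_v$ be independent size-biased versions of the $Y_v$.

*Gaussian chaos.* Here $\mu$ lives on a compact set $T\subset\mathbb R^d$. As in [K], let $K=\sum_{k\ge0}K_k$, with each $K_k$ continuous, nonnegative and positive definite on $T$. Assume that $K(x,y)=\log(1/|x-y|)+O(1)$, with $K=\infty$ on the diagonal. For $\gamma>0$ and independent centred Gaussian fields $\Phi_k$ with covariances $K_k$, put
$$M_n(dx)=\prod_{k<n}e^{\gamma\Phi_k(x)-\gamma^2K_k(x,x)/2}\,\mu(dx).$$
Write $\mu_x(r)=\mu\{y:|y-x|\le r\}$, and let $B$ be a standard Brownian motion.

**Theorem D.** *In both models $\mathbb EM=1_G\,\mu$. For cascades,*
$$G=\Big\{x:\ \int\prod_{v\le x\wedge y}\hat Y_v\ \mu(dy)<\infty\ \text{ a.s.}\Big\},$$
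*where the product is over the vertices common to $x$ and $y$. For Gaussian chaos,*
$$G=\Big\{x:\ \sup_{t\ge0}\ \mu_x(e^{-t})\,e^{\gamma B_t+\gamma^2t/2}<\infty\ \text{ a.s.}\Big\}.$$

**Previous results.** For cascades acting on general measures, Barral and Jin [BJ] give one sufficient and one necessary condition, and show that neither is exact. Exact criteria were known for the uniform measure (Kahane–Peyrière), for Markov and certain Gibbs measures, and for percolation weights (Fan); see the account in [BJ].

For Gaussian chaos, the classical criteria compare the dimension of $\mu$ with $\gamma^2/2$ [K, Be]. Theorem D also decides the case of equality. Lacoin [La] studies a different object, the renormalised critical chaos of a singular measure, with a nearly optimal envelope criterion.

## 2. Proof of Theorem A

Let $\mathcal G_k$ be generated by $\xi_0,\dots,\xi_k$ and the families of $\xi_0,\dots,\xi_{k-1}$. We use the standard description of $\mathbb Q$ [LPP, BK].

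- The family of $\xi_k$ has its original law biased by its total weight. Given this family, $\xi_{k+1}$ is chosen with probability proportional to weight.
- Given $\mathcal G_\infty$, the subtrees of the siblings of the spine are independent and have their $\mathbb P$-laws.
- Given $\mathcal F_k\vee\mathcal G_k$, the subtree at $\xi_k$, with its spine, has law $\mathbb Q$ started from the type of $\xi_k$.

Thus $\mathbb Q[W_n\mid\mathcal G_\infty]=D_n$ for finite $n$. Jensen's inequality gives the left-hand inequalities in parts 1 and 2 for such $n$. The Lebesgue decomposition of $\mathbb Q$ with respect to $\mathbb P$ [BK, HH] gives
$$\mathbb EW_\infty=w_\varnothing\mathbb Q(W_\infty<\infty).\tag{2}$$

**Lemma 1.** *Under $\mathbb Q$, the processes $1/W_n$ and $1/(c+D_n)$, for $c\ge0$, are supermartingales. Hence $W_n$ and $D_n$ converge in $(0,\infty]$. For every $q>0$, $\mathbb Q[W_n^q]\uparrow\mathbb Q[W_\infty^q]$ and $\mathbb Q[D_n^q]\uparrow\mathbb Q[D_\infty^q]$.*

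*Proof.* First, $\mathbb Q[1/W_{n+1}\mid\mathcal F_n]=\mathbb P(W_{n+1}>0\mid\mathcal F_n)/W_n$.

Next, put $w=w_{\xi_n}$ and $b=c+D_n-w$. Let $S$ be the total weight of an unbiased family of the type of $\xi_n$, so that $\mathbb ES=w$. By concavity, with $0/0=0$,
$$\mathbb Q\Big[\frac1{c+D_{n+1}}\Bigm|\mathcal G_n\Big]=\frac1w\,\mathbb E\Big[\frac S{b+S}\Big]\le\frac1{b+w}.$$
The last assertion follows from Jensen's inequality for the decreasing convex function $x^{-q}$, together with Fatou's lemma. ∎

In the next two subsections, $n$ is finite and fixed. For $|v|\le n$, let $T_v$ be the total weight of the descendants of $v$ in generation $n$. Thus $\mathbb E[T_v\mid\mathcal F_{|v|}]=w_v$.

### 2.1 The main inequality

We prove that for every $a>0$,
$$\mathbb Q[D_n\wedge a]\le12\,\mathbb Q[W_n\wedge a].\tag{3}$$

The obstacle is that a sibling $v$ may typically contribute much less than $w_v$, because the mean of $T_v$ comes from rare large values. But the spine could have moved to $v$, and $W_n$ would then probably have been large. We charge the weight of such siblings to that event.

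Call $v$ *light* if
$$\mathbb E[T_v1_{\{T_v\le a\}}\mid\mathcal F_{|v|}]\ge w_v/2,$$
and *heavy* otherwise. This depends only on the type and generation of $v$. A light individual has weight at most $2a$.

Let $\tau$ be the first $k\le n$ for which $\xi_k$ is heavy, with $\tau=\infty$ if there is none. Given $\mathcal G_k$, the variable $T_{\xi_k}$ has the size-biased version of its $\mathbb P$-law. On $\{\tau=k\}$ it therefore exceeds $a$ with conditional probability at least $1/2$. Since $W_n\ge T_{\xi_k}$,
$$a\,\mathbb Q(\tau\le n)\le2a\,\mathbb Q(W_n>a)\le2\,\mathbb Q[W_n\wedge a].\tag{4}$$

**Light siblings.** Let $D'$ be $w_{\xi_n}$ plus the total weight of the light siblings of $\xi_1,\dots,\xi_n$. Let $(V_i)$ list the variable $w_{\xi_n}\wedge a$ and the variables $T_v1_{\{T_v\le a\}}$ for these siblings.

Given $\mathcal G_\infty$, the $V_i$ are independent and lie in $[0,a]$. Their conditional means sum to at least $(D'\wedge a)/2$. Moreover,
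$$W_n\wedge a\ge a\Big(1-\prod_i(1-V_i/a)\Big).$$
Consequently
$$\mathbb Q[W_n\wedge a\mid\mathcal G_\infty]\ge a\big(1-e^{-(D'\wedge a)/(2a)}\big)\ge\tfrac14(D'\wedge a).\tag{5}$$

**Heavy siblings.** Let $\ell_k$ and $r_k$ be the total weights of the light and of the heavy children of $\xi_{k-1}$, counting $\xi_k$ itself. We claim that
$$D_n\wedge a\le D'\wedge a+a1_{\{\tau\le n\}}+\sum_{k=1}^nr_k1_{\{\tau>k,\ \ell_k\le3a\}} .$$
This is clear if $\tau\le n$. If $\tau>n$, then $D_n=D'+\sum_k r_k$, which proves the claim when every $\ell_k\le3a$. If $\tau>n$ and some $\ell_k>3a$, then $D'\ge\ell_k-w_{\xi_k}>a$, and the claim holds again.

Given $\mathcal G_{k-1}$ and the family of $\xi_{k-1}$, the spine moves to a light child with probability $\ell_k/(\ell_k+r_k)$. Therefore
$$
\begin{aligned}
\mathbb Q[r_k;\ \tau>k,\ \ell_k\le3a]
&=\mathbb Q\Big[\frac{r_k\ell_k}{\ell_k+r_k};\ \tau\ge k,\ \ell_k\le3a\Big]\\
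&\le3a\,\mathbb Q\Big[\frac{r_k}{\ell_k+r_k};\ \tau\ge k\Big]
=3a\,\mathbb Q(\tau=k).
\end{aligned}
$$
Summing over $k$ and using (4) and (5),
$$\mathbb Q[D_n\wedge a]\le\mathbb Q[D'\wedge a]+4a\,\mathbb Q(\tau\le n)\le(4+8)\,\mathbb Q[W_n\wedge a].$$
This is (3).

### 2.2 Higher moments

Let $q>1$, $a>0$ and $g(x)=(x\wedge a)^{q-1}$. We have
$$W_n^2=\sum_{|u|=n}w_u^2+\sum_{(v,v')}T_vT_{v'},$$
where $(v,v')$ runs over ordered pairs of distinct siblings in generations $1,\dots,n$.

If $T_v\le T_{v'}$, then $W_n\le2(W_n-T_v)$. By symmetry,
$$\sum_{(v,v')}T_vT_{v'}\,g(W_n)\le2^q\sum_{(v,v')}T_vT_{v'}\,g(W_n-T_v).$$
Under $\mathbb P$, given $\mathcal F_{|v|}$, the variable $T_v$ is independent of $(T_{v'},W_n-T_v)$. In the expectation of the right side we may therefore replace the first factor $T_v$ by $w_v$. Since $g$ is nondecreasing,
$$\mathbb E[W_n^2g(W_n)]\le2^q\,\mathbb E\Big[\Big(\sum_{|u|=n}w_u^2+\sum_{(v,v')}w_vT_{v'}\Big)g(W_n)\Big].$$
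By the definition of $\mathbb Q$, this reads
$$\mathbb Q[W_ng(W_n)]\le2^q\,\mathbb Q[D_ng(W_n)].$$
Hölder's inequality gives $\|W_n\wedge a\|_{L^q(\mathbb Q)}\le2^q\|D_n\|_{L^q(\mathbb Q)}$. Letting $a\to\infty$ proves part 2 for finite $n$; for $q=1$ the two expectations are equal. Lemma 1 gives the case $n=\infty$.

### 2.3 Parts 1 and 3

By bounded convergence, (3) and its Jensen counterpart also hold for $n=\infty$. Every $\varphi$ in part 1 has the form
$$\varphi(x)=\varphi(0+)+cx+\int(x\wedge a)\,\sigma(da),$$
with $c\ge0$ and $\sigma$ a positive measure. Since $x\wedge a\uparrow x$, part 1 follows.

Dividing the two inequalities for $x\wedge a$ by $a$ and letting $a\to\infty$ gives
$$\mathbb Q(W_\infty=\infty)\le\mathbb Q(D_\infty=\infty)\le12\,\mathbb Q(W_\infty=\infty).$$
Apply the second inequality to the subtree at $\xi_k$. Its martingale is at most that of the whole tree, and its spine decomposition differs from $D$ by the finite amount $\Delta_1+\dots+\Delta_k$. Hence
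$$\mathbb Q(D_\infty=\infty\mid\mathcal F_k\vee\mathcal G_k)\le12\,\mathbb Q(W_\infty=\infty\mid\mathcal F_k\vee\mathcal G_k).$$
By Lévy's zero–one law, $\{D_\infty=\infty\}\subset\{W_\infty=\infty\}$ a.s. The first inequality then forces equality of the two events, and (2) proves part 3.

The $L^1$ criterion follows from Scheffé's lemma. The $L^p$ criterion follows from Doob's theorem and the identity $\sup_n\mathbb EW_n^p=w_\varnothing\mathbb Q[W_\infty^{p-1}]$. ∎

### 2.4 Continuous time

Consider a branching diffusion as in [HH], and suppose that $W(t)=\sum_uH(t,X_u(t))$, with $H>0$, is a right-continuous martingale from every space-time starting point. The spine decomposition is
$$D(t)=H(t,\xi_t)+\sum_{S_k\le t}A_kH(S_k,\xi_{S_k}),$$
where the spine produces $A_k$ additional particles at its $k$-th fission time $S_k$.

Fix $t$ and index the process by generations. A particle born by time $t$ is weighted by $H$ at its time and place of birth. A particle alive at $t$ is given one child, of weight $H(t,X_u(t))$. That child is *frozen*: it and each of its descendants have exactly one child, of the same weight.

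The additive martingale of this discrete process is $\mathbb E[W(t)\mid\mathcal F_n]$, which converges to $W(t)$ in $L^1$. Its spine is eventually frozen with probability $\mathbb EW(t)/W(0)=1$. Both spine measures weight the choice of a particle $u$ alive at $t$ by $H(t,X_u(t))/W(0)$. So $(W_\infty,D_\infty)$ has the $\mathbb Q$-law of $(W(t),D(t))$, and parts 1 and 2 hold at time $t$.

Lemma 1 and Fatou's lemma give $\mathbb Q[1/(c+D(t))]\le1/(c+D(0))$ from every starting point. By the Markov property, $1/D(t)$ is a supermartingale. The case $t=\infty$ and part 3 now follow as above.

In the setting of [EHK], with branching rate $\beta$, the fission times given the path of the spine form a Poisson process of rate $2\beta(\xi_t)$. Also $\liminf_t e^{-\lambda t}h(\xi_t)=0$ by recurrence. The criterion for convergence of a Poisson sum therefore gives
$$\mathbb E_xW=h(x)\,\mathbb Q_x\Big(\int_0^\infty\beta(\xi_t)\big(1\wedge e^{-\lambda t}h(\xi_t)\big)\,dt<\infty\Big).\tag{6}$$

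## 3. Proof of the strong law (Theorem B, part 1)

Write $\Lambda_n(g)=\rho^{-n}Z_n(hg)$. Then $\Lambda_n(1)=W_n$ and $\mathbb E_x\Lambda_n(g)=h(x)P^ng(x)$. We must show that $\Lambda_n(g)\to W\pi(g)$.

By (M), $\pi P=\pi$, and bounded $P$-harmonic functions are constant. In particular, the stationary chain is ergodic. Also
$$\pi\big(|P^rg-\pi(g)|\big)\to0\qquad(g\in L^1(\pi)).\tag{7}$$
For bounded $g$ this is dominated convergence. It extends to all of $L^1(\pi)$ because $P$ is a contraction there.

In this section, "a.e." means $\mathbb P_x$-a.s. for $\pi$-almost every $x$. The main step is the bound $\limsup_n\Lambda_n(g)\le\kappa W\pi(g)$, along a subsequence of times, for *all* integrable $g\ge0$. It makes (7) sufficient, with no rate of convergence.

### 3.1 One-sided estimates

We truncate in the manner of [AH]. As we need only upper bounds, the bias caused by truncation has a favourable sign. This is why no moment condition appears.

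**Lemma 2.** *Let $(\mathcal H_j)$ be a filtration, and let $u$ range over a countable set. Let $Y^n_{j,u}\ge0$ be $\mathcal H_{j+1}$-measurable and, for fixed $n$ and $j$, conditionally independent given $\mathcal H_j$. Suppose that*
$$\sum_{j,u}\mathbb EY^n_{j,u}<\infty\ \text{ for each }n,\qquad\sum_{n,j,u}\mathbb E[(Y^n_{j,u})^2\wedge1]<\infty .$$
*Then, almost surely,*
$$\limsup_n\sum_{j,u}\big(Y^n_{j,u}-\mathbb E[Y^n_{j,u}\mid\mathcal H_j]\big)\le0 .$$

*Proof.* Put $\bar Y=Y1_{\{Y\le1\}}$ and $R_n=\sum_{j,u}(\bar Y^n_{j,u}-\mathbb E[\bar Y^n_{j,u}\mid\mathcal H_j])$. The summands are orthogonal, so $\sum_n\mathbb ER_n^2<\infty$ and $R_n\to0$ a.s.

By Borel–Cantelli, only finitely many of the $Y^n_{j,u}$ exceed $1$. Since $\bar Y\le Y$, the sum in the statement is at most $R_n$ for all large $n$. ∎

For a functional $U\ge0$ of the tree, let $U(u)$ be its value on the subtree at $u$. Put $\mathbb E_\nu=\int\nu(dx)\mathbb E_x$. Since $\pi P=\pi$, we have $\mathbb E_\nu Z_j=\rho^j\nu$. Hence
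$$\mathbb E_\nu\sum_u\big[(\rho^{-|u|}U(u))^2\wedge1\big]=\mathbb E_\nu\sum_{j\ge0}\rho^j\big[(\rho^{-j}U)^2\wedge1\big]\le\frac{2\rho}{\rho-1}\,\mathbb E_\nu U.\tag{8}$$
For the inequality, split the sum according to whether $\rho^j\le U$ and sum the two geometric series.

**Lemma 3.** *If $g_k\ge0$ and $\sum_k\pi(g_k)<\infty$, then a.e.*
$$\limsup_n\sum_{k=0}^{n-1}\big(\Lambda_{n-k}(g_k)-\Lambda_{n-k-1}(Pg_k)\big)\le0 .$$

*Proof.* Put $U_k=\Lambda_1(g_k)$, so that $\mathbb E_\nu U_k=\pi(g_k)$. Apply Lemma 2 with $\mathcal H_j=\mathcal F_j$ and
$$Y^n_{j,u}=1_{\{|u|=j<n\}}\,\rho^{-j}U_{n-1-j}(u).$$
Both sums in its hypotheses have finite $\nu$-integrals, the second by (8). So they are finite for almost every $x$. ∎

### 3.2 The main bound

**Lemma 4.** *Suppose that $\pi(A)>0$ and $P(x,\cdot\cap A)\le\kappa\,\pi(\cdot)$ for every $x$. Then for every $g\ge0$ in $L^1(\pi)$, a.e.*
$$\limsup_n\Lambda_n(g)\le\kappa W\pi(g).$$

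*Proof.* Let $N(x,dy)=P(x,dy)1_{A^c}(y)$ and $\pi_A=\pi(\cdot\cap A)$. Invariance gives $\pi=\pi_A+\pi N$, and ergodicity gives $\pi N^n(E)\to0$. Thus we have Kac's formula
$$\pi=\sum_{k\ge0}\pi_AN^k.\tag{9}$$
In particular, the functions $g_k=1_AN^kg$ satisfy $\sum_k\pi(g_k)=\pi(g)$.

Call $v$ a *founder* if $v=\varnothing$ or $X_v\in A$. The *clan* of a founder $v$ consists of $v$ and those of its descendants that are reached without meeting another founder. The clans partition the tree. Put
$$U_k=\rho^{-k}\sum_{|z|=k,\ z\text{ in the clan of }\varnothing}(hg)(X_z).$$
Then $\mathbb E_xU_k=h(x)N^kg(x)$, and
$$\Lambda_n(g)=U_n+\sum_{1\le|v|\le n,\ X_v\in A}\rho^{-|v|}U_{n-|v|}(v).\tag{10}$$

*The first term.* Let $\Gamma=\sum_kN^kg$. For each $j$ we have $\pi_AN^j\Gamma\le\pi_A\Gamma=\pi(g)<\infty$. By (9), $\Gamma$ is finite $\pi$-almost everywhere. Since $\mathbb E_x\sum_nU_n=h(x)\Gamma(x)$, we get $U_n\to0$ a.e.

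*The sum.* The *rank* of a founder, and of its clan, is the number of founders among its strict ancestors. Let $\mathcal H_j$ be generated by the families of all members of clans of rank less than $j$.

The founders of rank $j$ and their types are $\mathcal H_j$-measurable. By the branching property at stopping lines [J], their subtrees are conditionally independent, with laws $\mathbb P_{X_v}$. For such a founder, $U_k(v)$ is $\mathcal H_{j+1}$-measurable.

Let $Y^n_{j,v}$ be the term of $v$ in the sum in (10) if $v$ has rank $j$, and $0$ otherwise. The functional $1_A(X_\varnothing)U_k$ has $\mathbb E_\nu$-mean $\pi(g_k)$, which is summable in $k$. By (8), the hypotheses of Lemma 2 hold for almost every $x$.

Applying Lemma 2 and then Lemma 3, we obtain a.e.
$$\limsup_n\Lambda_n(g)\le\limsup_n\sum_{k=0}^{n-1}\Lambda_{n-k}(g_k)\le\limsup_n\sum_{k=0}^{n-1}\Lambda_{n-k-1}(Pg_k).$$
Since $g_k$ vanishes off $A$, we have $Pg_k\le\kappa\pi(g_k)$ everywhere. The last sum is therefore at most $\kappa\sum_{k<n}W_{n-k-1}\pi(g_k)$. This tends to $\kappa W\pi(g)$ by dominated convergence. ∎

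We now create such a set $A$ by marking individuals, in the spirit of the splitting technique for Markov chains [N].

**Lemma 5.** *Let $C$ be good, with $m$ as in (1), and put $\kappa=1/\pi(C)$. For every $g\ge0$ in $L^1(\pi)$, a.e.*
$$\limsup_n\Lambda_{nm}(g)\le\kappa W\pi(g).$$

*Proof.* The process $(Z_{nm})_n$ satisfies our assumptions with $\rho^m$ and $P^m$. So we may take $m=1$.

Since $E$ is countably generated, (1) provides a jointly measurable density $r:E^2\to[0,1]$ with
$$r(x,y)P(x,dy)=\delta1_C(x)1_C(y)\pi(dy).$$
Given the tree, mark each child $v$ of each $u$ independently with probability $r(X_u,X_v)$. This gives a branching process on $E\times\{0,1\}$ whose reproduction ignores the marks.

Let $P'$ be its spine kernel. Since $P'((x,i),\cdot)$ depends only on $x$, the new process satisfies (M) with $\pi'=\int\pi(dx)P'((x,0),\cdot)$. The first marginal of $\pi'$ is $\pi$. On $A=E\times\{1\}$ we have
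$$P'((x,i),dy\times\{1\})=\delta1_C(x)1_C(y)\pi(dy),\qquad\pi'(dy\times\{1\})=\delta\pi(C)1_C(y)\pi(dy).$$
So Lemma 4 applies to the marked process with this $A$ and $\kappa$. ∎

### 3.3 Conclusion

Let $g\ge0$ be $\pi$-integrable. Lemma 3, with only $g_0$ nonzero, gives $\limsup_n(\Lambda_{n+1}(g)-\Lambda_n(Pg))\le0$ a.e. Iterate this $r$ times, and apply Lemma 5 to $|P^rg-\pi(g)|$:
$$\limsup_n\Lambda_{nm+r}(g)\le\limsup_n\Lambda_{nm}(P^rg)\le W\pi(g)+\kappa W\pi\big(|P^rg-\pi(g)|\big).$$
The left side depends only on $r$ modulo $m$. Let $r\to\infty$ in each residue class and use (7). This gives
$$\limsup_n\Lambda_n(g)\le W\pi(g)\quad\text{a.e.}$$

For $0\le g\le1$, the same bound for $1-g$ gives convergence, because $\Lambda_n(1)\to W$. For general $g\ge0$, the matching lower bound follows by considering $g\wedge c$ and letting $c\to\infty$. By linearity, the assertion for $f\in L^1(\nu)$ is proved.

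It remains to treat every starting point when $0\le g\le1$. Let $E_0$ be the set of $x$ such that $\Lambda_n(g)\to W\pi(g)$ $\mathbb P_x$-a.s. It is measurable, and $\pi(E_0)=1$.

Let $W^u$ be the limit of the contribution to $W_n$ of the descendants of $u$. Put
$$W^{(\ell)}=\sum_{|u|=\ell,\ X_u\in E_0}W^u\le W .$$
The branching property and Fatou's lemma give $\liminf_n\Lambda_n(g)\ge W^{(\ell)}\pi(g)$, $\mathbb P_x$-a.s. for every $x$.

Restrict the sum defining $W^{(\ell)}$ to a fixed finite set of labels. Its difference from $W$ is the limit of the contribution of the remaining individuals of generation $\ell$. By Fatou's lemma, this difference has mean at most their expected total weight. Letting the finite set increase gives
$$\mathbb E_x[W-W^{(\ell)}]\le h(x)P^\ell(x,E_0^c),$$
which tends to $0$ by (M). Hence $\liminf_n\Lambda_n(g)\ge W\pi(g)$ $\mathbb P_x$-a.s. Applying this also to $1-g$ completes the proof. ∎

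## 4. Proof of the $L\log L$ criterion (Theorem B, part 2)

Apply Theorem A with $w_u=\rho^{-|u|}h(X_u)$, including the generation in the type. Write $\eta_n=X_{\xi_n}$.

**The dichotomy.** Let $\theta(x)=\mathbb Q_x(D_\infty<\infty)=\mathbb E_xW/h(x)$. We have $\mathbb Q_x(D_\infty<\infty\mid\mathcal G_k)=\theta(\eta_k)$. So $\theta$ is harmonic, hence constant. By Lévy's zero–one law, the constant is $0$ or $1$.

**Reduction to one excursion.** Work under the stationary law $\mathbb Q_\pi=\int\pi(dx)\mathbb Q_x$. The chain $\eta$ visits $C$ infinitely often, and $h$ is bounded on $C$. Thus $\liminf_n w_{\xi_n}=0$. Since $D_n$ converges, $D_\infty=\sum_k\Delta_k$.

Let $\tau(n)$ be the time of the first visit to $C$ strictly after $n$, and put
$$V_n=\rho^n\sum_{n<k\le\tau(n)}\Delta_k .$$
The sequence $(\eta_n,V_n)$ is stationary, and
$$D_\infty=V_0+\sum_{n\ge1}1_C(\eta_n)\rho^{-n}V_n.\tag{11}$$
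We claim that
$$\theta=1\iff\mathbb Q_\pi[\log(1+V_0);\ \eta_0\in C]<\infty.\tag{12}$$

Suppose that the expectation is finite. By Borel–Cantelli, only finitely many $n$ have $\eta_n\in C$ and $V_n>\rho^{n/2}$. So (11) is finite a.s., and $\theta=1$.

Conversely, suppose that $\theta=1$. Then only finitely many of the events $A_n=\{\eta_n\in C,\ V_n>\rho^n\}$ occur. By stationarity, the probabilities $\alpha(n)=\mathbb Q_\pi(A_n)$ are nonincreasing.

Let $\sigma_i$ be the time of the $i(m+1)$-th visit to $C$. Then $\sigma_{i+1}$ is a visit to $C$ strictly after $\sigma_i+m$, so $A_{\sigma_i+m}\in\mathcal G_{\sigma_{i+1}}$. By (1) and the strong Markov property,
$$\mathbb Q_\pi(A_{\sigma_i+m}\mid\mathcal G_{\sigma_i})\ge\delta\,\alpha(\sigma_i+m).$$
The conditional Borel–Cantelli lemma gives $\sum_i\alpha(\sigma_i+m)<\infty$ a.s. By the ergodic theorem, $\sigma_i=O(i)$ a.s. Monotonicity now gives $\sum_n\alpha(n)<\infty$, which is the moment condition in (12).

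**Passage to $L_C$.** Freeze each first return to $C$, as in Section 2.4. The unfrozen part of the resulting martingale has mean $h(x)\mathbb Q_x(\tau(0)>n)$, which tends to $0$ for $\pi$-almost every $x$. For such $x$, this martingale converges to $L_C$ in $L^1$. Its spine decomposition converges to
$$D_{\tau(0)}=V_0+\rho^{-\tau(0)}h(\eta_{\tau(0)}).$$
Theorem A with $\varphi(y)=\log(1+y)$ gives
$$\mathbb E_x[L_C\log(1+L_C)]\le h(x)\,\mathbb Q_x[\log(1+D_{\tau(0)})]\le12\,\mathbb E_x[L_C\log(1+L_C)].$$
Integrate over $C$ with respect to $\nu$. Since $D_{\tau(0)}-V_0$ is bounded and $\mathbb E_xL_C\le h(x)$, the condition in (12) is equivalent to the one in the theorem. ∎

## 5. Proof of Theorem C

We pass from lattice times to all times by the method of [AH, EHK]. Put $\Lambda_t(g)=e^{-\lambda t}Z_t(hg)$ and $W_t=\Lambda_t(1)$.

The martingale $W_t$ converges to $W$ along the rationals. Right-continuity of the paths and Fatou's lemma give $W_t\le\liminf_{s\downarrow t}W_s$ for every $t$. Hence $\limsup_{t\to\infty}W_t\le W$.

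Fix a continuous $g$ with $0\le g\le1$, and a rational $\varepsilon>0$. If the initial particle is alive at time $\varepsilon$, put
$$U=\varepsilon^{-1}\wedge\inf_{s\le\varepsilon}e^{-\lambda s}(hg)(X_\varnothing(s)).$$
Otherwise put $U=0$. Let $g_\varepsilon(x)=\mathbb E_xU/h(x)$. Then $0\le g_\varepsilon\le1$, and $g_\varepsilon\to g$ pointwise as $\varepsilon\downarrow0$.

Let $R_n=e^{-\lambda n\varepsilon}\sum_uU(u)$, where the sum is over the particles alive at time $n\varepsilon$, each restarted at that time. Then $\Lambda_t(g)\ge R_n$ for $n\varepsilon\le t\le(n+1)\varepsilon$. Conditional independence and the bound $U^2\le\varepsilon^{-1}U$ give
$$\mathbb E_x\big[(R_n-\Lambda_{n\varepsilon}(g_\varepsilon))^2\big]\le\varepsilon^{-1}e^{-\lambda n\varepsilon}h(x).$$
This is summable in $n$. By Theorem B applied to $(Z_{n\varepsilon})_n$, we get $R_n\to W\pi(g_\varepsilon)$ a.s.

Letting $\varepsilon\downarrow0$ gives $\liminf_t\Lambda_t(g)\ge W\pi(g)$. The same bound for $1-g$, together with $\limsup_t W_t\le W$, gives convergence. A countable convergence-determining family of bounded continuous functions gives the simultaneous statement. ∎

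## 6. Proof of Theorem D

For a Borel set $A$, put $\bar\mu(A)=\mathbb E\lim_nM_n(A)$. This set function is finitely additive and dominated by $\mu$, so it is a measure. Uniform approximation of continuous functions by simple functions shows that $\bar\mu=\mathbb EM$.

### 6.1 Cascades

Let $[u]$ be the set of rays through $u$. Apply Theorem A with
$$w_u=\mu([u])\prod_{v<u}Y_v,$$
the type of $u$ being $(u,w_u)$. Under $\mathbb Q$, the spine $x$ has law proportional to $\mu$. Given $x$, the variables along it are independent and size-biased.

Write $m_n=\mu([x|n])$ and $\Pi_n=\prod_{k<n}\hat Y_{x|k}$. Then
$$D_n=m_n\Pi_n+\sum_{k=1}^n(m_{k-1}-m_k)\Pi_k.\tag{13}$$
Since $\mathbb E[1/\hat Y_v]\le1$, the process $1/\Pi_n$ is a supermartingale, and $\Pi_n$ has a limit $\Pi_\infty\in(0,\infty]$. The integral in the definition of $G$ equals
$$J=m_\infty\Pi_\infty+\sum_{k\ge1}(m_{k-1}-m_k)\Pi_k,$$
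where $m_\infty=\mu(\{x\})$ and $0\cdot\infty=0$. For fixed $x$, finiteness of the series and finiteness of $J$ are tail events.

We check that $D_\infty=J$. This is clear if the series diverges a.s., so suppose that it converges a.s.

By the maximal inequality for $1/\Pi_k$, the event $\{\inf_{k\ge n}\Pi_k\ge\Pi_n/2\}$ has probability at least $1/2$. It is independent of $\Pi_n$. On this event, the tail of the series after $n$ is at least $(m_n-m_\infty)\Pi_n/2$. Since the tail tends to $0$, we get $(m_n-m_\infty)\Pi_n\to0$ in probability. Hence $D_\infty=J$.

By part 3 of Theorem A, $\bar\mu$ has total mass $\mu(G)$. Now restrict $\mu$ to a cylinder $[u]$. For $x\in[u]$ this changes only finitely many terms of $J$. Therefore $\bar\mu([u])=\mu(G\cap[u])$ for every $u$, and $\bar\mu=1_G\mu$. ∎

### 6.2 Gaussian chaos

**Step 1: comparison.** Let $K$ and $K'$ be sums of continuous, nonnegative, positive definite kernels on a compact set $A$. We claim that
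$$K\le K'+c\ \text{ on }A^2\quad\Longrightarrow\quad\bar\mu\ge\bar\mu'\ \text{ on }A.\tag{14}$$

Kahane's convexity inequality [K] states that increasing a continuous covariance pointwise decreases the expectation of a bounded concave function of the total chaos mass. By compactness, for each $n$ and all large $m$,
$$\sum_{k<n}K_k\le\sum_{k<m}K'_k+c+1\quad\text{on }A^2.$$
Thus for Borel $A'\subset A$ and $b>0$,
$$\mathbb E[M_n(A')\wedge b]\ge\mathbb E[(\Theta M'_m(A'))\wedge b],$$
where $\Theta$ is a fixed independent lognormal variable of mean one. Letting $m$, then $n$, then $b$ tend to infinity proves (14).

**Step 2: two cascades.** Translate the dyadic grid by a uniform vector in $[0,1]^d$. Let $I_n(x)$ be the cube of side $2^{-n}$ containing $x$. For each $x$, the probability that $\operatorname{dist}(x,\partial I_n(x))<2^{-n}(n+1)^{-2}$ is at most $2d(n+1)^{-2}$.

By Borel–Cantelli and Fubini, we can fix a translation for which the compact sets
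$$T_N=\big\{x\in T:\ \operatorname{dist}(x,\partial I_n(x))\ge N^{-1}2^{-n}(n+1)^{-2}\text{ for all }n\ge0\big\}$$
cover $\mu$-almost all of $T$. For $\theta\in\{0,2\}$, put $t_n=n\log2+\theta\log(n+1)$ and
$$K^{(\theta)}(x,y)=\sum_{k\ge0}(t_{k+1}-t_k)1_{\{I_k(x)=I_k(y)\}}.$$
Each summand is positive definite and is continuous on $T_N^2$.

If $x,y\in T_N$ first lie in different cubes at generation $n$, then $K^{(\theta)}(x,y)=t_n$ and
$$N^{-1}2^{-n}(n+1)^{-2}\le|x-y|\le c\,2^{-n}.$$
So $K^{(0)}-c_N\le K\le K^{(2)}+c_N$ on $T_N^2$. By (14), $\bar\mu^{(2)}\le\bar\mu\le\bar\mu^{(0)}$. It remains to show that $\bar\mu^{(\theta)}=1_G\mu$ for both values of $\theta$.

On each unit cube, the chaos of $K^{(\theta)}$ is a lognormal cascade. In the notation of Section 6.1,
$$m_n=\mu(I_n(x)),\qquad\Pi_n=\exp(\gamma B_{t_n}+\gamma^2t_n/2).$$
By (13), for $n\ge1$,
$$m_n\Pi_n\le D_n\le\sum_{k=1}^nm_{k-1}\Pi_k.\tag{15}$$

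**Step 3: the errors are logarithmic.** Put
$$F_x(t)=\gamma B_t+\gamma^2t/2+\log\mu_x(e^{-t}).$$
Fix $j\ge0$ with $2^j\ge\sqrt d$. For $2^{-n-1}\le r\le2^{-n}$, the numbers $m_{n-1}$, $m_n$ and $\mu_x(r)$ all lie between $m_{n+j+1}$ and $\mu_x(2^{j+1-n})$.

For a cube $I$ of generation $n+j+1$, let $I^*$ be its closed $2^{j+1-n}$-neighbourhood. The set of $x$ with $\mu_x(2^{j+1-n})>n^2m_{n+j+1}$ is covered by the cubes with $\mu(I)<n^{-2}\mu(I^*)$. The sets $I^*$ have bounded overlap, so this set has measure $O(n^{-2})$. Thus $\mu$-almost every $x$ lies in only finitely many such sets.

The Gaussian tail bound and Borel–Cantelli show that the oscillation of $B$ on an interval of length $O(\log n)$ around $n\log2$ is a.s. $O(\log n)$. Consequently, for $\mu$-almost every $x$, almost surely,
$$\log(m_n\Pi_n)=F_x(t)+O(\log n),\qquad\log(m_{n-1}\Pi_n)=F_x(t)+O(\log n),\tag{16}$$
uniformly for $n\log2\le t\le(n+1)\log2$.

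**Step 4: such errors do not matter.** The function $(1+t)^{1/3}-1$ has a square-integrable derivative on $[0,\infty)$. By the Cameron–Martin theorem, adding a multiple of it to $B$ gives an equivalent law. The events
$$\Big\{\sup_{t\ge0}\big(F_x(t)+ct^{1/3}\big)<\infty\Big\},\qquad c\in\mathbb R,$$
each have probability $0$ or $1$ by Kolmogorov's law. So they all have the same probability, and it is $1$ exactly when $x\in G$.

If $x\in G$, take $c=1$. By (16), $\sum_nm_{n-1}\Pi_n<\infty$, and (15) gives $D_\infty<\infty$.

If $x\notin G$, take $c=-1$. By (16), $\sup_nm_n\Pi_n=\infty$. Since $D_n$ converges, (15) gives $D_\infty=\infty$.

Section 6.1 now yields $\bar\mu^{(\theta)}=1_G\mu$ for both $\theta$, which completes the proof. ∎

**An integral test.** Suppose that
$$\mu_x(e^{-t})=\exp\big(-\gamma^2t/2-\gamma\sqrt t\,\psi(t)+O(t^{1/3})\big),$$
with $\psi$ positive and nondecreasing. By Step 4, $x\in G$ exactly when $\sqrt t\,\psi(t)$ is an upper function for Brownian motion. By the Kolmogorov–Petrovsky test, this holds if and only if
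$$\int_1^\infty\psi(t)\,e^{-\psi(t)^2/2}\,\frac{dt}t<\infty .$$
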